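\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\E}{\mathop{\bf E\/}\nolimits}
\renewcommand{\Pr}{\mathop{\bf Pr\/}\nolimits}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title{Improved bounds on the concentration of divisors, and a disproof of
the Ford--Green--Koukoulopoulos conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Erd\H{o}s--Hooley function $\Delta(n)$ is the largest number of divisors
of $n$ in an interval $(e^u,e^{u+1}]$. Ford, Green and Koukoulopoulos
(Invent.\ Math., 2023) proved that $\Delta(n)\ge(\log\log n)^{\eta-o(1)}$ for
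almost all $n$, where $\eta=0.35332\ldots$, and conjectured that this exponent
is sharp. We disprove the conjecture, and we show that it is not far off: for
almost all $n$,
\[ (\log\log n)^{0.355}\le\Delta(n)\le(\log\log n)^{0.4}. \]
The previous upper exponent was $0.6102\ldots$. We also prove
$\sum_{n\le x}\Delta(n)\ll x(\log\log x)^{1.4}$. Here the previous exponent was
$2.5$, and it is known that the exponent cannot be below $1.3533$.

The upper bounds adapt the potential function argument of Li and Wootters
(RANDOM, 2018) for list decoding random linear codes. They rest on an
inequality for the tree formed by a cluster of divisors. This inequality favors
lopsided trees, and a lopsided tree gives the counterexample.
\end{abstract}

\section{Introduction}\label{sec:intro}
The \emph{Erd\H{o}s--Hooley function} measures how tightly the divisors of an
integer can cluster:
\[ \Delta(n)=\max_{u\in\mathbb{R}}\ \#\{d\mid n:\ e^u<d\le e^{u+1}\}. \]
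A typical $n$ has about $(\log n)^{\log 2}$ divisors, and their logarithms are
spread over an interval of length $\log n$, so most windows are empty. A
classical theorem says that some windows are nevertheless crowded.

\begin{theorem}[Maier and Tenenbaum \cite{MT84,MT85}]\label{thm:mt}
For almost all $n$,
\[ (\log\log n)^{0.2875}\le\Delta(n)\le(\log\log n)^{1+o(1)}. \]
\end{theorem}

The lower bound proved Erd\H{o}s's conjecture that almost every integer has two
divisors within a factor $2$ of each other. Two questions have guided the
subject since. One is to find the right exponent in Theorem~\ref{thm:mt}. The
other is to estimate the mean value of $\Delta$, which Hooley \cite{Hoo79}
applied to problems of Waring type and to Diophantine approximation.

Both questions are about random subset sums, because the logarithms of the
divisors of a squarefree $n$ are the subset sums of $\{\log p: p\mid n\}$. A new
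prime factor adds a random translate of the current set of sums. A random binary
linear code grows in the same way when it receives a new generator, and
$\Delta(n)$ corresponds to the largest number of codewords in a Hamming ball. Li
and Wootters \cite{LW18} controlled that number with an exponential potential
function. We bring their method to divisors.

\paragraph{Our contributions.}
\begin{itemize}
\item \textbf{The conjectured exponent is wrong.} Ford, Green and
Koukoulopoulos \cite{FGK23} conjectured that the right exponent in
Theorem~\ref{thm:mt} is $\eta=0.35332\ldots$. We show that
$\Delta(n)\ge(\log\log n)^{0.355}$ for almost all $n$.

\item \textbf{A nearby upper bound.} We show that
$\Delta(n)\le(\log\log n)^{0.4}$ for almost all $n$. The range of possible
exponents shrinks from $[0.3533,0.6103]$ to $[0.355,0.4]$.

\item \textbf{The mean value.} We show that the average of $\Delta(n)$ over
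$n\le x$ is $O((\log\log x)^{1.4})$. The range of possible exponents shrinks
from $[1.3533,2.5]$ to $[1.3533,1.4]$.
\end{itemize}

We do not determine either exponent exactly. The two upper bounds are proved by
the potential method, and need only standard estimates for primes. The
counterexample is suggested by the potential analysis, but we verify it through
a criterion from \cite{FGK23}, stated below as Theorem~\ref{thm:fgk}.

\subsection{Outline of paper}
Section~\ref{sec:prev} reviews earlier bounds and states our theorems.
Section~\ref{sec:simple} contains the main potential argument, in a simple model
of random subset sums. Section~\ref{sec:int} deduces both upper bounds, with a
routine reduction deferred to Appendix~\ref{app:model}. Section~\ref{sec:lb}
disproves the conjecture, and can be read independently.

\subsection{Notation}
Logarithms and entropies are to base $e$. We write $A\ll B$ for $A=O(B)$, with
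an absolute constant, and $\tau(n)$ for the number of divisors of $n$.
\emph{Almost all} means all outside a set of natural density zero.

For a sequence of reals $\bb=(b_1,\dots,b_k)$, let $\mu_\bb$ be the measure that
puts a unit mass at each of the $2^k$ subset sums, and let
\[ D_\ell(\bb)=\max_{y}\ \mu_\bb\big((y-\ell,y]\big). \]
If $n=p_1\cdots p_k$ is squarefree, then
$\Delta(n)=D_1(\log p_1,\dots,\log p_k)$. Integrals without limits are over
$\mathbb{R}$. If $g\ge0$ and $b$ is a random variable with density at most
$\rho$, then Fubini's theorem gives
\begin{equation}\label{eq:cross}
\E\int g(y)\,g(y-b)\,dy\ \le\ \rho\Big(\int g\Big)^2 .
\end{equation}

\section{Previous Work and Our Results}\label{sec:prev}
We treat typical integers in \S\ref{ssec:normal} and the mean value in
\S\ref{ssec:mean}. The book \cite{HT88} covers the early history of both.

\subsection{The Normal Order}\label{ssec:normal}
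Maier and Tenenbaum \cite{MT09} improved the exponents in Theorem~\ref{thm:mt}
to $0.33827\ldots$ and $\log2$. The best upper bound that we know of is due to
de la Bret\`eche and Tenenbaum.

\begin{theorem}[\cite{BT23}]
For almost all $n$, $\Delta(n)\le(\log\log n)^{0.6102\ldots+o(1)}$.
\end{theorem}

Ford, Green and Koukoulopoulos \cite{FGK23} reduced the lower bound to an
optimization problem. Let $\mathbf{A}$ contain each positive integer $i$
independently with probability $1/i$. Let $\beta_k$ be the supremum of the $c<1$
for which, with probability tending to $1$ as $D\to\infty$, the set
$\mathbf{A}\cap[D^c,D]$ has $k$ distinct subsets with the same sum. Put
\[ \zeta_+=\limsup_{k\to\infty}\frac{\log k}{\log(1/\beta_k)}. \]
For a probability measure $\nu$ on $\{0,1\}^k$ and a subspace $V\le\QQ^k$, let
$H_\nu(V)$ be the entropy of the coset $\omega+V$, where $\omega\sim\nu$.

\begin{theorem}[{\cite[Theorem 7 and \S2]{FGK23}}]\label{thm:fgk}
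\leavevmode
\begin{enumerate}
\item For almost all $n$, $\Delta(n)\ge(\log\log n)^{\zeta_+-o(1)}$.
\item Let $\langle\one\rangle=V_0<V_1<\dots<V_\ell=\QQ^k$ be subspaces spanned
by vectors in $\{0,1\}^k$. Let $1\ge c_1>\dots>c_{\ell+1}>0$, and let $\nu_j$ be
a probability measure on $V_j\cap\{0,1\}^k$. Suppose that
\begin{equation}\label{eq:entropy}
\sum_{j=1}^{\ell}(c_j-c_{j+1})H_{\nu_j}(V'_j)
+\sum_{j=1}^{\ell}c_j\dim(V'_j/V'_{j-1})
\ >\ \sum_{j=1}^{\ell}c_j\dim(V_j/V_{j-1})
\end{equation}
for every chain $\langle\one\rangle=V'_0\le V'_1\le\dots\le V'_\ell$ with
$V'_j\le V_j$ for all $j$ and $V'_j\ne V_j$ for some $j$. Then
$\beta_k\ge c_{\ell+1}$.
\end{enumerate}
\end{theorem}

They applied this criterion to the chain given by the levels of a complete
binary tree, with optimal thresholds and measures, and obtained
$\zeta_+\ge\eta=0.35332277\ldots$. They conjectured that nothing does
asymptotically better.

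\begin{conjecture}[\cite{FGK23}]\label{conj}
We have $\zeta_+=\eta$, and $\Delta(n)=(\log\log n)^{\eta+o(1)}$ for almost all
$n$.
\end{conjecture}

\subsubsection{Our results for the normal order}
Both parts of Conjecture~\ref{conj} are false.

\newcommand{\thmlb}{We have $\zeta_+>0.355$. Consequently,
$\Delta(n)\ge(\log\log n)^{0.355}$ for almost all $n$.}
\begin{theorem}\label{thm:lb}\thmlb\end{theorem}

On the other hand, no construction can do very much better.

\begin{theorem}\label{thm:normal}
For almost all $n$, $\Delta(n)\le(\log\log n)^{2/5}$.
\end{theorem}

Together with Theorem~\ref{thm:fgk}, these results give $0.355<\zeta_+\le0.4$.

The earlier upper bounds \cite{MT85,MT09,BT23} also reveal the prime factors one
at a time. They follow the moments of the number of divisors in a window. Our
potential records, in addition, the steps at which those divisors came together.
We also use the classical fact that $k$ numbers have at most $3^k$ differences
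of subset sums; see \cite{EH79,MT84}.

\subsection{The Mean Value}\label{ssec:mean}
Hooley \cite{Hoo79} bounded the mean value by $O((\log x)^{4/\pi-1})$. After
work of Hall and Tenenbaum it was known to lie between a constant times
$\log\log x$ and $\exp((\log\log x)^{1/2+o(1)})$; see \cite{HT88}.
Koukoulopoulos and Tao \cite{KT23} were the first to bound it by a power of
$\log\log x$, with exponent $11/4$. The best bounds that we know of are the
following.\footnote{A lower bound with exponent $3/2$ has sometimes been quoted
from a preprint version of \cite{BT25}. To our knowledge it is not in the final
version. It would be incompatible with Theorem~\ref{thm:mean}.}

\begin{theorem}[Lower bound \cite{FKT24}; upper bound \cite{BT25}]
As $x\to\infty$,
\[ x(\log\log x)^{1+\eta-o(1)}\ \le\ \sum_{n\le x}\Delta(n)\ \ll\
x(\log\log x)^{5/2}. \]
\end{theorem}

\subsubsection{Our results for the mean value}
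We bring the two exponents within $0.047$ of each other.

\begin{theorem}\label{thm:mean}
For $x\ge100$, $\ \sum_{n\le x}\Delta(n)\ll x(\log\log x)^{7/5}$.
\end{theorem}

As in \cite{KT23}, we sort integers by how dense the divisors of their smooth
parts become. As in \cite{FKT24}, the integers that matter have twice the usual
density of prime factors up to some scale, and the usual density afterwards.
There are about $\log\log x$ scales, and we show that each contributes at most
$(\log\log x)^{2/5}$.

\section{Simplified result for random subset sums}\label{sec:simple}
From now on, $\delta=10^{-5}$ and $\gamma=33/83<0.398$. The logarithm of the
$i$th prime factor of a typical integer is spread over a range of length roughly
$e^i$. This motivates the following statement, which is the core of both upper
bounds.

\begin{theorem}\label{thm:sums}
Let $m\ge m_0\ge1$. Let $b_1,\dots,b_m$ be independent real random variables,
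and suppose that $b_i$ has density at most $e^{-(1-\delta)i}$ for each $i>m_0$.
Then, with probability $1-O(e^{-\delta m_0})$,
\[ D_1(b_1,\dots,b_m)\ \le\ (3m)^{\gamma}\,D_1(b_1,\dots,b_{m_0}). \]
\end{theorem}

\subsection{The approach of \cite{LW18}}
Let $L(y)$ count the words of a binary linear code in the ball around $y$, and
put $g=e^{\lambda L}-1$. After a random generator $b$ is added, the count is at
most $L(y)+L(y+b)$. So the new $g$ is at most
\[ g(y)+g(y+b)+g(y)g(y+b). \]
This potential is due to Guruswami, H{\aa}stad, Sudan and Zuckerman
\cite{GHSZ02}. Li and Wootters noticed that the first two terms double the mean
of $g$ whatever $b$ is, while the last term is nonnegative and has tiny
expectation. Applying Markov's inequality to that term alone shows that, with
high probability, the mean of $g$ essentially doubles at every step.

By \eqref{eq:cross}, the same argument applies to subset sums. It gives a bound
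linear in $m$, because it charges the same price for every collision. In our
setting a collision at step $t$ is exponentially unlikely in $t$, so we will
charge it a price proportional to $t$.

\subsection{Proof of Theorem~\ref{thm:sums}}
We may assume that $m_0$ is large. Fix $b_1,\dots,b_{m_0}$ and let $S$ be the
set of their subset sums. For $m_0\le t\le m$ and $y\in\mathbb{R}$, define the
\emph{list}
\[ X_t(y)=\Big\{(\omega_i)_{m_0<i\le t}\in\{0,1\}^{t-m_0}:\
y-\sum_i\omega_ib_i\in S+[0,1)\Big\}. \]
Define $X^+_t(y)$ in the same way, with $(-1,2)$ in place of $[0,1)$. Then
$X_t(y)\subseteq X^+_t(y')$ whenever $|y-y'|<1$. At most
$|X_m(y)|\,D_1(b_1,\dots,b_{m_0})$ subset sums lie in $(y-1,y]$, so it is enough
to prove $|X_m(y)|\le(3m)^\gamma$ for all $y$.

A nonempty set $X$ of strings has a \emph{top branching time} $c(X)$ and a
\emph{weight} $w(X)$. If $|X|=1$, put $c(X)=0$ and $w(X)=1$. Otherwise let
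$c(X)$ be the largest index at which two members of $X$ differ. That coordinate
splits $X$ into two parts $X',X''$, and we put
\[ w(X)=c(X)+w(X')+w(X''). \]
Repeated splitting arranges $X$ into a binary tree, and $w(X)$ is the number of
leaves plus the sum of all branching times. Adding strings preserves existing
branchings, so $w$ is monotone under inclusion.

Let $\kappa=1-\log2-3\delta$. Put $A_t(y)=\exp(\kappa\,w(X_t^+(y)))$ if
$X^+_t(y)$ is nonempty, and $A_t(y)=0$ otherwise. Our potential is
\[ \Phi_t=2^{-t}\int A_t(y)\,dy . \]

\begin{lemma}\label{lem:potential}
With probability $1-O(e^{-\delta m_0})$, we have $\Phi_t\le5$ for all $t$.
\end{lemma}
\begin{proof}
At the start, $\Phi_{m_0}\le3e^\kappa<4.5$. Splitting $X^+_t(y)$ by its last
coordinate gives $X^+_{t-1}(y)$ and $X^+_{t-1}(y-b_t)$. According to which of
these are empty, $A_t(y)$ is $0$, $A_{t-1}(y)$, $A_{t-1}(y-b_t)$, or
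$e^{\kappa t}A_{t-1}(y)A_{t-1}(y-b_t)$. Hence $\Phi_t\le\Phi_{t-1}+Z_t$, where
\[ Z_t=2^{-t}e^{\kappa t}\int A_{t-1}(y)A_{t-1}(y-b_t)\,dy\ \ge 0. \]
By \eqref{eq:cross},
\[ \E[Z_t\mid b_1,\dots,b_{t-1}]\ \le\
2^{-t}e^{\kappa t}e^{-(1-\delta)t}\,4^{t-1}\Phi_{t-1}^2
\ =\ \tfrac14e^{-2\delta t}\Phi_{t-1}^2 . \]
By Markov's inequality, the event that $\Phi_{t-1}\le5$ and $Z_t>e^{-\delta t}$
has probability at most $7e^{-\delta t}$. If this happens for no $t$, then by
induction $\Phi_t\le4.5+\sum_{i>m_0}e^{-\delta i}\le5$ for all $t$.
\end{proof}

So heavy lists are rare. It follows that a new shift is unlikely to merge two of
them.

\begin{lemma}\label{lem:merge}
With probability $1-O(e^{-\delta m_0})$, the following holds for all
$m_0<t\le m$ and all $y$. If $X'=X_{t-1}(y)$ and $X''=X_{t-1}(y-b_t)$ are both
nonempty, then
\begin{equation}\label{eq:merge}
w(X')+w(X'')\ \le\ 0.322\,t+0.938\max\big(c(X'),c(X'')\big).
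\end{equation}
\end{lemma}
\begin{proof}
Let $s$ be the maximum in \eqref{eq:merge}. If $s=0$, the left side is $2$ and
the inequality holds. So fix $m_0<s<t$, and condition on values of
$b_1,\dots,b_{t-1}$ for which $\Phi_s\le5$.

Let $Y(v)$ be the set of $y$ for which $X_s(y)$ is nonempty and has weight at
least $v$. If an interval $[a,a+1)$ with $a\in\mathbb{Z}$ meets $Y(v)$, then
$A_s\ge e^{\kappa v}$ on the whole interval, by monotonicity of $w$. Hence
$Y(v)$ is covered by at most $5\cdot2^se^{-\kappa v}$ unit intervals.

The members of $X'$ agree in all coordinates above $s$. Therefore $y$ lies in
$Y(w(X'))+\sum_{s<i<t}\{0,b_i\}$, and similarly for $y-b_t$ and $X''$. Put
$q=\lceil0.322t+0.938s\rceil$. If \eqref{eq:merge} fails with these values of
$s$ and $t$, then
\[ b_t\ \in\ \bigcup_{v=0}^{q}\big(Y(v)-Y(q-v)\big)
+\sum_{s<i<t}\{0,\pm b_i\}. \]
This set does not depend on $b_t$, and its measure is at most
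$50(q+1)4^se^{-\kappa q}3^{t-s}$. Numerically,
\[ 0.938\kappa>0.2877>\log(4/3),\qquad
0.322\kappa>0.0987>\log3-1+3\delta . \]
So $b_t$ falls in the set with probability $O(te^{-2\delta t})$. Sum over $s$
and $t$, and apply Lemma~\ref{lem:potential}.
\end{proof}

At each branching in the tree of a list, the two parts are of the form in
Lemma~\ref{lem:merge}, once the coordinates from the branching time upward are
deleted. It remains to solve an extremal problem about trees.

\begin{lemma}\label{lem:tree}
Suppose that every branching in the tree of $X$, with time $t$ and parts
$X',X''$, satisfies \eqref{eq:merge}. Then $|X|\le w(X)^\gamma$.
\end{lemma}
\begin{proof}
Write $w_\theta=w-\theta c$. We prove by induction that
$|X|\le B^{1-\gamma}w_\theta(X)^\gamma$ for all three pairs $(\theta,B)$ in the
table. The first pair gives the lemma.
\[
\begin{array}{cc|cc|cc}
\theta & B & \theta' & B' & a & a^{0.66}\\ \hline
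0    & 1    & 0.71 & 1.52 & 4.1  & 2.537\ldots\\
0.71 & 1.52 & 0.55 & 1.3  & 1.9  & 1.527\ldots\\
0.55 & 1.3  & 0.55 & 1.3  & 2.39 & 1.777\ldots
\end{array}
\]
Each row satisfies
\[ 0.322(a-1)\le1-\theta,\qquad 0.938(a-1)\le a\theta',\qquad
B'+1\le a^{0.66}B. \]
The claim holds for singletons, since $w_\theta=1$ and $B\ge1$. Otherwise label
the two parts of $X$ so that $c(X')\ge c(X'')$. Multiplying \eqref{eq:merge} by
$a-1$ and using the first two inequalities, we get
\[ w_\theta(X)=(1-\theta)c(X)+w(X')+w(X'')\ \ge\
a\big(w_{\theta'}(X')+w(X'')\big). \]
The induction hypothesis and H\"older's inequality now give
\[ |X|\ \le\ (B')^{1-\gamma}w_{\theta'}(X')^\gamma+w(X'')^\gamma
\ \le\ (B'+1)^{1-\gamma}\big(w_\theta(X)/a\big)^\gamma . \]
Since $\gamma/(1-\gamma)=0.66$, the third inequality completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
On the event of Lemma~\ref{lem:merge}, every nonempty list has weight at most
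$m+0.322m+0.938m\le3m$. Apply Lemma~\ref{lem:tree}.
\end{proof}

\section{Upper bounds for integers}\label{sec:int}
In this section we prove Theorems~\ref{thm:normal} and~\ref{thm:mean}. The mean
value is carried by integers whose divisors are dense at some scale, and
Theorem~\ref{thm:sums} does not apply there. We first give a version of the
argument of \cite{LW18} that handles this case.

\subsection{A potential with restarts}
Jaber, Kumar and Zuckerman \cite{JKZ25} used this kind of potential to bound an
expected maximum, in linear hashing. We need stronger tail bounds. We get them by
halving the exponent in the potential whenever a step goes badly.

\begin{lemma}\label{lem:restart}
Let $b_1,\dots,b_k$ be independent, with densities at most
$\rho_1,\dots,\rho_k$, and put $\sigma(\bb)=\sum_i2^i\rho_i$. Let $f\ge0$ be
bounded and integrable, and let $M>0$ satisfy
$M\ge\sup f+16\sigma(\bb)\|f\|_1$. Then there is a function $\tilde M\ge M$ of
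$\bb$ such that $\E\tilde M^2\le2M^2$ and
\[ \int\big(e^{(f*\mu_\bb)/\tilde M}-1\big)\ \le\ 2^{k+2}\|f\|_1/M . \]
\end{lemma}
\begin{proof}
Put $\psi=2\|f\|_1/M$, which we may assume is positive. Let $f_0=f$ and
$f_i(y)=f_{i-1}(y)+f_{i-1}(y-b_i)$. We choose $M=M_0\le M_1\le\dots\le M_k$ so
that
\[ \Psi_i:=2^{-i}\int g_i\ \le\ 2\psi,\qquad\text{where } g_i=e^{f_i/M_i}-1 . \]
Since $e^z-1\le2z$ on $[0,1]$, we have $\Psi_0\le\psi$. The choice
$M_i=M_{i-1}$ gives $\Psi_i=\Psi_{i-1}+Z_i$, where
$Z_i=2^{-i}\int g_{i-1}(y)g_{i-1}(y-b_i)\,dy\ge0$. By \eqref{eq:cross},
\[ \E[Z_i\mid b_1,\dots,b_{i-1}]\le2^{i-2}\rho_i\Psi_{i-1}^2
\le2^i\rho_i\psi^2 . \]
We make this choice unless $\Psi_{i-1}+Z_i>2\psi$. In that case we
\emph{restart}, by putting $M_i=2M_{i-1}$. Convexity then gives
$g_i(y)\le\frac12(g_{i-1}(y)+g_{i-1}(y-b_i))$, so
$\Psi_i\le\Psi_{i-1}/2\le\psi$.

From the start, or from any restart, another restart requires the later $Z_i$ to
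sum to more than $\psi$. By Markov's inequality this has conditional probability
at most $\psi\sigma(\bb)\le1/8$. So there are at least $r$ restarts with
probability at most $8^{-r}$, and $\tilde M=M_k$ satisfies
$\E\tilde M^2\le M^2\sum_{r\ge0}4^r8^{-r}=2M^2$.
\end{proof}

\begin{corollary}\label{cor:crude}
In the setting of Lemma~\ref{lem:restart},
$(\E D_\ell(\bb)^2)^{1/2}\ll(k+1)(1+\ell\sigma(\bb))$ for every $\ell>0$.
\end{corollary}
\begin{proof}
Let $f$ be the indicator of $[0,2\ell)$ and let $M=1+32\ell\sigma(\bb)$. Then
$f*\mu_\bb\ge D_\ell(\bb)$ on some interval of length $\ell$. Hence
$e^{D_\ell(\bb)/\tilde M}-1\le2^{k+3}$, and so
$D_\ell(\bb)\le(k+4)\tilde M$.
\end{proof}

\subsection{A random model}
Let $x$ be large, $T=\lceil\log\log x\rceil$ and $L=\lceil(\log T)^2\rceil$. We
write $A\lesssim B$ for $A\ll L^{O(1)}B$.

Block $1$ consists of the primes with $\log p\le e$. For $2\le j\le T$, block
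$j$ consists of the primes with $e^{j-1}<\log p\le e^j$. By Mertens' theorem,
the sum of $1/p$ over block $j$ is $\lambda_j=1+O(e^{-j})$. Let
$K=(K_1,\dots,K_T)$ be independent Poisson variables with means $\lambda_j$.
From block $j$ draw $K_j$ primes independently, choosing $p$ with probability
$1/(p\lambda_j)$. Each draw gives a \emph{shift} $\log p+e^{-j}\xi$, with a
fresh uniform $\xi\in[0,1]$. Let $\bb$ list the shifts block by block, in the
order drawn, and put
\[ \Delta^*=\Big(2+\sum_jK_je^{-j}\Big)D_1(\bb). \]
The next lemma is proved in Appendix~\ref{app:model}.

\begin{lemma}\label{lem:model}
\leavevmode
\begin{enumerate}
\item Given $K$, the shifts are independent. Those from block $j$ lie in
$[0,2e^j]$ and have density $O(e^{-j})$.
\item For every nondecreasing function $F\ge0$,
\[ \sum_{n\le x}F(\Delta(n))\ \ll\ x\sum_{q\ \mathrm{squarefull}}
\frac{\log(eq)}{q}\,\E F\big(2\tau(q)\Delta^*\big). \]
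\end{enumerate}
\end{lemma}

For $0\le t\le T$ put
\[ k_t=K_1+\dots+K_t,\qquad W_t=2^{k_t}e^{-t},\qquad \cW=\sum_{t=0}^TW_t . \]
Thus $W_t$ is roughly the number of subset sums per unit length after $t$
blocks, and $W_0=1$. Let $\bb_{u,v}$ list the shifts from the blocks $u<j\le v$.
Given $K$, Lemma~\ref{lem:model} shows that
\begin{equation}\label{eq:sigma}
\sigma(\bb_{u,v})\ \ll\ 2^{-k_u}\sum_{u<t\le v}W_t .
\end{equation}
In particular, Corollary~\ref{cor:crude} gives, for every $K$,
\begin{equation}\label{eq:crude}
\E[D_1(\bb)\mid K]\ \ll\ (k_T+1)\,\cW .
\end{equation}

For $0\le s\le T$, let $Q_s$ be the law of $K$ when the means of
$K_1,\dots,K_s$ are doubled. So $Q_0$ is the original law. Call $K$
\emph{$s$-regular} if, for all $0\le a\le a'\le T$,
\[ \Big|k_{a'}-k_a-\sum_{a<j\le a'}(1+\mathbb{I}[j\le s])\Big|
\ \le\ \tfrac{\delta}{2}(a'-a)+L . \]
By the Chernoff bound for Poisson variables and a union bound, $K$ is
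$s$-regular with $Q_s$-probability $1-O(T^{-10})$. If $K$ is $s$-regular, then
$K_j\ll L$ for all $j$, $k_T\ll T$, and
\begin{equation}\label{eq:slopes}
\begin{aligned}
W_a&\le e^{L-(a'-a)/3}\,W_{a'} &&\text{for } a\le a'\le s,\\
W_{a'}&\le e^{L-(a'-a)/4}\,W_a &&\text{for } s\le a\le a' .
\end{aligned}
\end{equation}

\subsection{Proofs of Theorems~\ref{thm:normal} and~\ref{thm:mean}}
For regular $K$, the factor $k_T+1$ in \eqref{eq:crude} can essentially be
replaced by $T^\gamma$.

\begin{lemma}\label{lem:regular}
If $K$ is $s$-regular for some $s$, then
$\E[\Delta^*\mid K]\lesssim T^\gamma\cW$.
\end{lemma}
\begin{proof}
All expectations in this proof are conditional on $K$. Since
$\Delta^*\ll L\,D_1(\bb)$, it suffices to bound $\E D_1(\bb)$.

If $s\le6L$, put $u=0$. Otherwise let $u$ maximize $W_t$ over
$0\le t\le s-6L$. In both cases $u\ge s-9L$, by \eqref{eq:slopes}. If $u>0$,
then \eqref{eq:slopes} also gives
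\begin{equation}\label{eq:u}
W_u\le e^{-L}\cW,\qquad \sum_{t\le u}W_t\ll LW_u .
\end{equation}
Write $\bb'=\bb_{0,u}$ and $\bb''=\bb_{u,T}$.

\emph{Step 1: the large shifts, in windows of length $e^u$.} We claim that
\begin{equation}\label{eq:coarse}
\E D_{e^u}(\bb'')\ \lesssim\ T^\gamma\,\cW/W_u .
\end{equation}
By \eqref{eq:sigma}, $1+e^u\sigma(\bb'')\ll\cW/W_u$. Put $m_0=L^2$. If $\bb''$
has at most $m_0$ entries, then \eqref{eq:coarse} follows from
Corollary~\ref{cor:crude}.

Otherwise, suppose that the $i$th entry of $\bb''$ comes from block $j$.
Regularity gives $i\le(1+\delta/2)(j-u)+10L$. The $i$th entry of $e^{-u}\bb''$
has density $O(e^{u-j})$, and this is at most $e^{-(1-\delta)i}$ for $i>m_0$. So
Theorem~\ref{thm:sums} applies to $e^{-u}\bb''$. By Corollary~\ref{cor:crude}
for the first $m_0$ entries, the event in that theorem contributes
$O(T^\gamma m_0\cW/W_u)$ to the expectation. By Cauchy--Schwarz and
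Corollary~\ref{cor:crude} for all of $\bb''$, its complement contributes
$O(e^{-\delta m_0/2}\,T\,\cW/W_u)$. This proves \eqref{eq:coarse}. If $u=0$ the
lemma follows, so assume that $u>0$.

\emph{Step 2: the small shifts.} Let $N(y)=\mu_{\bb'}((y-2,y])$. This function
is supported on an interval of length $O(Le^u)$. Apply Lemma~\ref{lem:restart}
to $\bb'$ and the indicator of $[0,2)$, with $M=1+32\sigma(\bb')$. By
\eqref{eq:sigma} and \eqref{eq:u}, $M\ll LW_u$. We obtain $\tilde M$, depending
only on $\bb'$, with $\int(e^{N/\tilde M}-1)\le2^{k_u+3}/M$.

Let $f=\max(N-L\tilde M,0)$. Since $z-L\le e^{-L}(e^z-1)$ for $z\ge L$,
\begin{equation}\label{eq:excess}
\E\|f\|_1\ \le\ e^{-L}\,2^{k_u+3}\,\E\tilde M/M\ \ll\ e^{-L}2^{k_u}.
\end{equation}
Also, at every point,
\begin{equation}\label{eq:split}
N*\mu_{\bb''}\ \le\ O\big(L^2\tilde M\,D_{e^u}(\bb'')\big)+f*\mu_{\bb''}.
\end{equation}

\emph{Step 3: the excess.} Condition on $\bb'$ and apply
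Lemma~\ref{lem:restart} to $\bb''$ and $f$, with
\[ M'=D_2(\bb')+16\sigma(\bb'')\|f\|_1\ \ge1 . \]
Since $\|f\|_1\le\|N\|_1=2^{k_u+1}$, the resulting $\tilde M'$ satisfies
$\int(e^{(f*\mu_{\bb''})/\tilde M'}-1)\le2^{k_T+3}$. So every unit interval
contains a point where $f*\mu_{\bb''}\le(k_T+4)\tilde M'$. By
Corollary~\ref{cor:crude}, \eqref{eq:sigma}, \eqref{eq:u} and \eqref{eq:excess},
\[ \E\tilde M'\ \ll\ \E M'\ \ll\ TLW_u+e^{-L}\cW\ \lesssim\ Te^{-L}\cW . \]

Finally, $(N*\mu_{\bb''})(y)=\mu_\bb((y-2,y])$ is at least $D_1(\bb)$ throughout
some unit interval. So \eqref{eq:split} gives
\[ D_1(\bb)\ \lesssim\ \tilde M\,D_{e^u}(\bb'')+T\tilde M' . \]
The two factors in the first term are independent, and
$\E\tilde M\lesssim W_u$. By \eqref{eq:coarse},
$\E D_1(\bb)\lesssim T^\gamma\cW+T^2e^{-L}\cW\lesssim T^\gamma\cW$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
The sequence $W_t\prod_{j\le t}e^{1-\lambda_j}$ is a nonnegative martingale of
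mean $1$, and it is within a constant factor of $W_t$. So, with probability
$1-o(1)$, $\max_tW_t\le L$ and $K$ is $0$-regular. In that case $\cW\ll L^2$ by
\eqref{eq:slopes}. Lemma~\ref{lem:regular} and Markov's inequality show that
$\Delta^*/T^{0.399}\to0$ in probability.

Apply Lemma~\ref{lem:model} with $F(z)=\mathbb{I}[z>T^{0.399}]$. The sum of
$\log(eq)/q$ over squarefull $q$ converges. By dominated convergence, only
$o(x)$ integers $n\le x$ have $\Delta(n)>T^{0.399}$. For large $x$ and
$\sqrt x<n\le x$, we have $T^{0.399}\le(\log\log n)^{2/5}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
The sum of $\tau(q)\log(eq)/q$ over squarefull $q$ converges. So, by
Lemma~\ref{lem:model} with $F(z)=z$, it suffices to show
$\E\Delta^*\lesssim T^{1+\gamma}$.

Let $G_s$ be the event that $W_s=\max_tW_t$. The density of $Q_s$ with respect
to $Q_0$ is $\prod_{j\le s}2^{K_j}e^{-\lambda_j}$, which is within a constant
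factor of $W_s$. Hence
\[ \E\Delta^*\ \ll\ \sum_{s=0}^T\E_{Q_s}
\Big[\mathbb{I}[G_s]\,\frac{\E[\Delta^*\mid K]}{W_s}\Big]. \]
If $G_s$ holds and $K$ is $s$-regular, then $\cW\ll LW_s$ by \eqref{eq:slopes}.
The fraction is then $\lesssim T^\gamma$ by Lemma~\ref{lem:regular}.

On all of $G_s$, the fraction is $O(T(k_T+2)^2)$ by \eqref{eq:crude}. Under
$Q_s$ this bound has second moment $O(T^6)$, and regularity fails with
probability $O(T^{-10})$. By Cauchy--Schwarz, irregular $K$ contribute $O(1)$.
So each of the $T+1$ terms is $\lesssim T^\gamma$.
\end{proof}

\section{Lower bound from lopsided trees}\label{sec:lb}
We now turn to the counterexample.

\begin{theorem}[Theorem~\ref{thm:lb}, restated]\thmlb\end{theorem}

In the construction of \cite{FGK23}, the two children of a vertex branch at the
same time. The right side of \eqref{eq:merge}, however, involves the
\emph{larger} of their two times. Pulling the times apart relaxes
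\eqref{eq:merge} to first order, and reduces the number of leaves only to second
order. We show that the same gain occurs in the entropy condition
\eqref{eq:entropy}, at every vertex at once. (A gain at the top of the tree can
already be seen in \cite{FGK23}: the value of $\beta_4$ announced there is
slightly larger than the one given by the symmetric tree.)

Fix
\[ r_0=0.174,\qquad r_1=0.114,\qquad \alpha=3/8,\qquad \theta=10^{-5}. \]
View finite binary words as the vertices of an infinite tree. The \emph{time} of
$v=v_1\cdots v_d$ is $t_v=r_{v_1}\cdots r_{v_d}$, and the root has time $1$. For
$0<z\le1$ and $i\in\{0,1\}$, let $n_i(z)$ be the number of words that begin with
$i$ and have time at least $z$.

Let $H_\alpha=1.094780\ldots$ be the entropy of the distribution
$(\frac38,\frac5{16},\frac5{16})$. For $\pi_0,\pi_1\in[0,1]$ put
\[ h(\pi_0,\pi_1)=(\pi_0+\pi_1-2\pi_0\pi_1)\log2+\pi_0\pi_1H_\alpha . \]
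This is increasing in each argument, because $H_\alpha>\log2$. Define
$g(z)=h(\alpha^{n_0(z)},\alpha^{n_1(z)})$ for $\theta<z\le1$, and $g(z)=0$ for
$z\le\theta$.

\begin{lemma}\label{lem:numeric}
For every $0\le u<1$, we have $\int_u^1(g(z)-1)\,dz>0$.
\end{lemma}
\begin{proof}
The function $g$ is nondecreasing, so it suffices to treat $u=0$. Let
$J=\int_0^1\alpha^{n_0(z)+n_1(z)}dz$. List the times of the nonroot vertices as
$z_1\ge z_2\ge\cdots$. The first six are
\[ 0.174,\quad0.114,\quad0.030276,\quad0.019836,\quad0.019836,\quad0.012996 . \]
From these six terms alone,
\[ 1-J=(1-\alpha)\sum_{j\ge1}\alpha^{j-1}z_j\ >\ \tfrac58\cdot0.2225\ >\ 0.139 . \]
We have $n_i(z)=0$ for $z>r_i$, and $n_i(r_iz)=1+n_0(z)+n_1(z)$ for $z\le1$.
Hence $\int_0^1\alpha^{n_i(z)}dz=1-r_i+r_i\alpha J$. Since $r_0+r_1=0.288$ and
$0.288\alpha=0.108$,
\begin{align*}
\int_0^1h\big(\alpha^{n_0(z)},\alpha^{n_1(z)}\big)\,dz
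&=1.712\log2-(1.892\log2-H_\alpha)J\\
&>1.18666-0.21666\cdot0.861\ >\ 1.0001 .
\end{align*}
Discarding $z\le\theta$ costs at most $\theta H_\alpha<0.00002$.
\end{proof}

\paragraph{The subspaces.}
Fix $0<\eps<1$. Call $v$ \emph{internal} if $t_v\ge\eps$. The \emph{leaves} are
the noninternal children of internal vertices. Let $k$ be their number, and use
them to index the coordinates of $\QQ^k$.

For an internal vertex $v$, let $\phi_v(\omega)$ be the entry of $\omega$ at the
leftmost leaf under $v0$, minus its entry at the leftmost leaf under $v1$. There
are $k-1$ such functionals, and only constant vectors are annihilated by all of
them. So they form a basis for the functionals that vanish on $\one$.

An internal vertex $v$ is \emph{split at time $t$} if $t_v\ge t$. Let $V(t)$ be
the space of vectors that are constant under every unsplit vertex. It is spanned
by $0/1$ vectors, and it is cut out by the $\phi_v$ with $v$ internal and
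unsplit. Let $1=c_1>\dots>c_\ell$ be the distinct times of the internal
vertices, and put $c_{\ell+1}=\theta\eps$ and $V_j=V(c_j)$. Then
$\langle\one\rangle<V_1<\dots<V_\ell=\QQ^k$.

\paragraph{The measures.}
For each $t$ we draw a vector $\omega\in V(t)\cap\{0,1\}^k$ by working up the
tree. Each vertex $v$ receives a string $\omega_v$, indexed by the leaves under
it. If $v$ is a leaf or is unsplit, then $\omega_v$ is zero. If $v$ is split,
then $\omega_v$ is the concatenation of $\omega_{v0}$ and $\omega_{v1}$,
modified as follows using an independent random seed attached to $v$.
\begin{itemize}
\item If both halves are zero, do nothing with probability $\alpha$. Otherwise
replace one half, chosen uniformly, by the all-ones string.
\item If exactly one half is zero, replace it by the all-ones string with
probability $1/2$.
\item If neither half is zero, do nothing.
\end{itemize}
Let $\nu(t)$ be the law of the string $\omega$ at the root, and put
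$\nu_j=\nu(c_j)$. Fix a total order $\prec$ on the internal vertices in which
each vertex comes after all its descendants.

\begin{lemma}\label{lem:vertex}
Let $v$ be internal, let $0<t\le t_v$, and let $\omega\sim\nu(t)$. Then
\[ H\big(\phi_v(\omega)\ \big|\ \phi_u(\omega):u\prec v\big)\ \ge\ g(t/t_v). \]
\end{lemma}
\begin{proof}
The steps at the ancestors of a vertex $u$ only add a constant to the string
under $u$. So $\phi_u(\omega)$ depends only on the seeds at $u$ and its
descendants. For $u\prec v$, these do not include the seed at $v$. We may
therefore condition instead on all seeds except the one at $v$, which can only
lower the entropy.

After this conditioning, $\phi_v(\omega)$ has entropy $H_\alpha$, $\log2$ or $0$
in the three cases above. The strings $\omega_{v0}$ and $\omega_{v1}$ are
independent. The probability that $\omega_{vi}$ is zero is $\pi_i=\alpha^{m_i}$,
where $m_i\le n_i(t/t_v)$ is the number of split vertices in the subtree at
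$vi$. So the conditional entropy is $h(\pi_0,\pi_1)\ge g(t/t_v)$.
\end{proof}

Gaussian elimination now reduces the entropy condition to one inequality for
each vertex.

\begin{lemma}\label{lem:condition}
These subspaces, thresholds and measures satisfy the hypothesis of
Theorem~\ref{thm:fgk}(2).
\end{lemma}
\begin{proof}
Let $(V'_j)$ be a chain as in that theorem. For $t\in(c_{j+1},c_j]$ we have
$V(t)=V_j$ and $\nu(t)=\nu_j$; put $V'(t)=V'_j$ and $H(t)=H_{\nu_j}(V'_j)$. For
$0<t\le c_{\ell+1}$, put $V'(t)=V'_\ell$ and $H(t)=0$. By partial summation,
\eqref{eq:entropy} is equivalent to
\begin{equation}\label{eq:integral}
\int_0^1\Big(H(t)-\dim\big(V(t)/V'(t)\big)\Big)\,dt\ >\ 0 .
\end{equation}

Let $\Lambda(t)$ be the space of functionals that vanish on $V'(t)$. Write each
nonzero element in the basis $(\phi_v)$, and call the last vertex with a nonzero
coefficient its \emph{pivot}. The number of distinct pivots is $\dim\Lambda(t)$.
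Every unsplit internal vertex is a pivot, because $V'(t)\le V(t)$. So the set
$P(t)$ of split pivots has size $\dim(V(t)/V'(t))$.

For each $v\in P(t)$, choose an element of $\Lambda(t)$ with pivot $v$. Its
value at $\omega$ is determined by the coset $\omega+V'(t)$. Given the
$\phi_u(\omega)$ with $u\prec v$, the elements chosen for earlier pivots are
known, and this value determines $\phi_v(\omega)$. The chain rule and
Lemma~\ref{lem:vertex} give
\[ H(t)\ \ge\ \sum_{v\in P(t)}g(t/t_v). \]
This also holds for $t\le c_{\ell+1}$, since then $t/t_v\le\theta$.

The space $\Lambda(t)$ grows with $t$. So for each internal $v$, the set
$\{t:v\in P(t)\}$ is an interval $(u_vt_v,t_v]$ with $0\le u_v\le1$. The
integral in \eqref{eq:integral} is therefore at least
\[ \sum_v t_v\int_{u_v}^1\big(g(z)-1\big)\,dz . \]
Since $V'_j\ne V_j$ for some $j$, some $u_v$ is less than $1$. By
Lemma~\ref{lem:numeric} the sum is positive.
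\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Define $a$ by $r_0^a+r_1^a=1$. Since
\[ 0.174^{0.355}+0.114^{0.355}\ >\ 0.53751+0.46259\ >\ 1, \]
we have $a>0.355$. The sum of $t_v^a$ over the leaves is $1$, and each leaf has
$t_v<\eps$. So $k\ge\eps^{-a}$. By Lemma~\ref{lem:condition} and
Theorem~\ref{thm:fgk}(2), $\beta_k\ge\theta\eps$. Letting $\eps\to0$ gives
$\zeta_+\ge a>0.355$. The bound on $\Delta(n)$ follows from
Theorem~\ref{thm:fgk}(1).
\end{proof}

\section{Conclusion}
Weighting the potential of \cite{LW18} by branching times restricts the shape of
every cluster of divisors. The restriction gives upper bounds on the normal and
mean orders of $\Delta$ whose exponents are within $0.05$ of the lower bounds.
It also points to the lopsided clusters that disprove Conjecture~\ref{conj}.
Several questions remain.
\begin{enumerate}
\item Is $\Delta(n)=(\log\log n)^{\zeta_+ +o(1)}$ for almost all $n$? Is the
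exponent of the mean value exactly $1+\zeta_+$?
\item What is $\zeta_+$? The parameters in \S\ref{sec:lb} were chosen to be easy
to check, and we do not expect them to be optimal. We do not know whether chains
that come from trees are the best ones.
\item Lemma~\ref{lem:merge} counts differences of subset sums, rather than
pairs, only between the top two branching times. Carrying this saving further
down the tree should lower the exponent $2/5$.
\end{enumerate}

\appendix
\section{From integers to the random model}\label{app:model}
Here we prove Lemma~\ref{lem:model}. The passage to a logarithmic average in its
second part is a standard device; see \cite{HT88}.

\begin{proof}[Proof of Lemma~\ref{lem:model}]
(1) Only the density bound needs proof. A shift from block $j$ takes values $v$
that are within a constant factor of $e^j$. Its density at $v$ is at most
\[ \frac{e^j}{\lambda_j}\sum_{v-e^{-j}\le\log p\le v}\frac1p . \]
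By the Brun--Titchmarsh inequality the sum has $O(e^ve^{-2j})$ terms, and each
term is $O(e^{-v})$. So the density is $O(e^{-j})$.

(2) In this proof $m$ denotes a squarefree integer. Each $n$ factors uniquely as
$qm$, with $q$ squarefull and coprime to $m$. Sorting divisors by their greatest
common divisor with $q$ gives $\Delta(qm)\le\tau(q)\Delta(m)$. In the same way,
$\Delta(pm)\le2\Delta(m)$ for a prime $p\nmid m$.

Fix $q\le x$, and put $X=x/q$ and $G(m)=F(2\tau(q)\Delta(m))$. For $m\le X$ we
have $\log(eX)\le X/m+\sum_{p\mid m}\log p$. By Chebyshev's bound,
\[ \log(eX)\sum_{m\le X}F\big(\tau(q)\Delta(m)\big)
\ \le\ \sum_{m\le X}G(m)\Big(\frac Xm+\sum_{p\le X/m}\log p\Big)
\ \ll\ X\sum_{m\le x}\frac{G(m)}m . \]

In the model, each prime $p$ with $\log p\le e^T$ is drawn a Poisson number of
times with mean $1/p$, independently of the other primes. So for $m\le x$, the
primes drawn have product $m$ with probability
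$m^{-1}\exp(-\sum_j\lambda_j)\gg1/(m\log x)$. On this event, each subset sum of
$\bb$ exceeds the logarithm of the corresponding divisor of $m$ by an amount
between $0$ and $\sum_jK_je^{-j}$. Hence $\Delta(m)\le\Delta^*$, and
\[ \sum_{m\le x}\frac{G(m)}m\ \ll\ (\log x)\,\E F\big(2\tau(q)\Delta^*\big). \]
Combine the last two displays, use $\log x\le\log(eX)\log(eq)$, and sum over
$q$.
\end{proof}

\end{document}
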